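# On the Birational Boundedness of Log Calabi–Yau Threefolds in Positive Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider rationally chain connected $\epsilon$-lc threefold pairs $(X,B)$ with $-(K_X+B)$ nef, in characteristic $p>5$. Setting aside canonical Calabi–Yau threefolds, we prove that they are birationally bounded over $\mathbb Z$. No $F$-splitting and no bound on the coefficients of $B$ is needed, and Fano threefolds of Picard number $1$ are included.

## 1. Introduction

In characteristic zero, boundedness for rationally connected log Calabi–Yau varieties rests on vanishing theorems, generic smoothness and the canonical bundle formula. All three fail in characteristic $p$. We show that birational boundedness of threefolds can be proved without them.

**Theorem 1.1.** *Fix $0<\epsilon\le 1$. There is an integer $d(\epsilon)$ with the following property. Let $(X,B)$ be a pair such that*

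- *$X$ is a projective threefold over an algebraically closed field $k$ of characteristic $p>5$;*
- *$X$ is rationally chain connected;*
- *$(X,B)$ is $\epsilon$-lc and $-(K_X+B)$ is nef; and*
- *$B\neq0$, or $K_X+B\not\equiv0$, or $X$ is not canonical.*

*Then $X$ is birational to a hypersurface of degree at most $d(\epsilon)$ in $\mathbb P^4_k$. In particular these threefolds are birationally bounded over $\operatorname{Spec}\mathbb Z$.*

This strengthens a theorem of Stigant [St, Theorem 1.1]. That theorem also assumes that $X$ is terminal and $F$-split, that $K_X+B\equiv 0$, that the coefficients of $B$ exceed a fixed $\delta$, and that $p>7,2/\delta$. Its conclusion leaves out the threefolds birational to a Fano variety of Picard number $1$.

Our last hypothesis excludes only canonical threefolds with $K_X\equiv0$ and $B=0$. The proof in [St] excludes them too, as its Lemma 7.1 requires a non-zero boundary. None of them is smooth, $F$-split and rationally chain connected [PZ], but we do not settle this case in general. Nor do we prove boundedness up to isomorphism, which is asked for in [St, Question 1.3].

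The characteristic zero counterpart of Theorem 1.1 is due to Birkar [Bi2], following work on threefolds in [CDHJS]. In characteristic $p$, the closest results concern varieties of Fano type. Sato [Sa] studied weak Fano threefolds of fixed Gorenstein index. J. Liu [Li] and X. Jiang [XJ] recently proved that $\epsilon$-lc weak log Fano threefolds are bounded when $p$ is sufficiently large. For those threefolds their conclusion is stronger than ours. Theorem 1.1 requires no bigness and holds for every $p>5$, and its proof does not use their results.

The MMP reduces Theorem 1.1 to Mori fibre spaces. For those over a point we prove the following. The notion of type is introduced in Definition 2.1.

**Theorem 1.2.** *There is an absolute constant $C$ such that every $\mathbb Q$-factorial terminal Fano threefold $X$ of Picard number $1$ in characteristic $p>5$ satisfies one of the following.*

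1. *$X$ is birational to a Mori fibre space of type $\frac12$ over a curve or a surface.*
2. *For some $m\geq 1$, the system $|-mK_X|$ is birational and $(-mK_X)^3\le C$.*

Several of our arguments have earlier models.

- Proposition 3.7 produces sections with the trace of Frobenius, as do Mustață–Schwede [MS] and Zhuang [Zh].
- Lemma 4.3 is a version, for imperfect residue fields, of the surface estimates behind Shokurov's conjecture on conic bundles; see [HJL].
- Proposition 4.5 plays the role of Witaszek's weak canonical bundle formula [Wi].
- Section 5 follows the strategy of C. Jiang [CJ] and [St].
- Proposition 6.1 borrows from the Sarkisov program of Hacon–McKernan [HM].
- In characteristic zero, small Seshadri constants produce fibrations [EKL, HK, Na]. Those proofs differentiate families of divisors. In Theorem 6.4 we use the cone theorem instead.

Sections 2 and 3 contain definitions and tools. Sections 4, 5 and 6 treat Mori fibre spaces over a surface, a curve and a point. Both theorems are proved in Section 7.

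## 2. Definitions

Unless stated otherwise, varieties are projective over an uncountable algebraically closed field $k$ of characteristic $p>5$.

### 2.1. MMP Singularities

Divisors have real coefficients, except that *Weil divisors* are integral. We write $a(E,X,B)$, or $a(E)$, for the log discrepancy. A pair is *$\epsilon$-lc* if $a(E)\ge\epsilon$ for all prime divisors on or over $X$. We say *sub $\epsilon$-lc* if $B$ need not be effective.

The total space of a *Mori fibre space* is always $\mathbb Q$-factorial and terminal, so in dimension three its singularities are isolated. On normal surfaces we use Mumford's intersection numbers. We abbreviate rationally chain connected to RCC.

**Definition 2.1.** A normal threefold $X$ is *of type $\epsilon$* if there are a resolution $\pi\colon W\to X$ and an snc divisor $B_W$ with coefficients at most $1-\epsilon$, such that $-(K_W+B_W)$ is nef and $\pi_*B_W\ge0$.

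We may replace $(W,B_W)$ by its crepant pullback to any higher log resolution. So being of type $\epsilon$ is preserved by birational contractions.

### 2.2. Very General Points

We fix a countable algebraically closed field $k_0\subset k$ over which the given data are defined. A point is *very general* if it lies in no proper closed subset defined over $k_0$. The group $\operatorname{Aut}(k/k_0)$ permutes the very general points transitively. Images under this group are called *conjugates*.

A subvariety is *mobile* if it contains a very general point. All but countably many points of a mobile curve are very general.

The *width* of a nef and big divisor $L$ is the finite number
$$w(L)=\sup\{\operatorname{mult}_xD:\ 0\le D\equiv L\},\qquad x\text{ very general}.$$

### 2.3. Boundedness

A set of threefolds, over varying fields, is *birationally bounded* if its members are birational to hypersurfaces of bounded degree. Equivalently, they are birational to geometric fibres of one family of finite type over $\mathbb Z$. It is enough to find on each member a Weil divisor $M$ of bounded volume with $|M|$ birational.

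None of our bounds depends on $k$ or $p$.

## 3. Preliminary Results

We first state the results that we quote.

**Theorem 3.1.** *Let $(X,B)$ be a threefold pair with $B\ge0$, and let $X\to V$ be a morphism.*

1. *If $(X,B)$ is $\mathbb Q$-factorial and dlt, there is a terminating $(K_X+B)$-MMP over $V$. Every negative extremal ray is spanned by a curve $C$ with $-(K_X+B)\cdot C\le6$* [BW, HNT].
2. *If $(X,B)$ is klt, $L$ is nef, and $L-(K_X+B)$ is nef and big, then $L$ is semiample* [BW, Theorem 1.2].
3. *There is a birational morphism $\pi\colon Y\to X$ with $\pi^*(K_X+B)=K_Y+B_Y+N$. Here $(Y,B_Y)$ is $\mathbb Q$-factorial and dlt, and $N\ge0$ lies over the non-lc locus* [HNT, Proposition 3.5].
4. *If $(X,B)$ is klt and $A$ is ample, then $(X,B+A')$ is lc for some $0\le A'\sim_{\mathbb R}A$* [Bi1, Lemma 9.2].

We often use the following consequence of (1). If $K_X+B$ is nef over $V$ and $A$ is the pullback of an ample Cartier divisor on $V$, then $K_X+B+6A$ is nef. The same holds relative to a further base.

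**Theorem 3.2.** *Let $(X,B)$ be a klt threefold pair.*

1. *If $X$ is RCC, so is every resolution of $X$* [GNT, Theorem 4.8].
2. *Let $X\to S$ be a contraction to a surface, with $-(K_X+B)$ ample over $S$. Then $S$ has $W\mathcal O$-rational singularities* [NT, §3]. *Hence the exceptional locus of a log resolution of $S$ is a disjoint union of trees of smooth rational curves* [CR, §4.6].

**Theorem 3.3** (Miyaoka–Mori; see [Ko1, II.5.8]). *Let $H,M$ be nef $\mathbb R$-Cartier divisors on a normal surface $V$, with $K_V\cdot H<0<M\cdot H$. Then $V$ contains a mobile rational curve $\ell$ with*
$$M\cdot\ell\le \frac{5\,M\cdot H}{-K_V\cdot H}.$$

The usual constant is $4$. Using $5$ lets us perturb $H$ to an ample $\mathbb Q$-divisor.

**Lemma 3.4.** *Let $G$ be a mobile prime divisor on a normal variety with an RCC resolution. Then uncountably many conjugates of $G$ are linearly equivalent to $G$.*

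*Proof.* The resolution has trivial Albanese variety, so the class group is countable. The conjugates of $G$ cover the very general points, so there are uncountably many of them. Some class therefore contains uncountably many, and we conjugate one of these back to $G$. ∎

The next lemma is a relative form of [St, Theorem 3.9].

**Lemma 3.5.** *Let $(X,B)$ be a threefold pair with $B\ge0$, and let $R$ be a $(K_X+B)$-negative extremal ray of $\overline{NE}(X/V)$. Then either $R$ is spanned by a curve $C$ with $-(K_X+B)\cdot C\le6$, or $R$ is a limit of rays spanned by contracted curves in the non-lc locus.*

*Proof.* Take $Y$ as in Theorem 3.1(3), and let $R'$ be a $(K_Y+B_Y+N)$-negative extremal ray over $V$. It is a limit of rays spanned by curves. If $N\cdot R'<0$, these curves eventually lie in $\operatorname{Supp}N$. Otherwise Theorem 3.1(1) shows that $R'$ is spanned by a curve of $-(K_Y+B_Y+N)$-degree at most $6$.

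The image of $\overline{NE}(Y/V)$ is dense in $\overline{NE}(X/V)$. As $R$ is extremal, it is a limit of images of such rays $R'$. Suppose it is a limit of rays spanned by curves with $-(K_X+B)\cdot C\le6$. Since $R$ is negative, these curves have bounded degree. They therefore lie in finitely many classes, and one of them spans $R$. ∎

**Lemma 3.6.** *Let $X$ be of type $\epsilon$, with $W$ as in Definition 2.1.*

1. *Let $X\to V$ be a contraction such that $K_W$ is not pseudo-effective over $V$. Then $X$ is birational to a Mori fibre space of type $\epsilon$ whose base dominates $V$.*
2. *Suppose $X$ is $\mathbb Q$-factorial and $Z\ge0$. There is $c>0$ such that $-K_X$ is a limit of classes of effective divisors $B$ with $(X,B+cZ)$ $\frac\epsilon2$-lc.*

*Proof.* (1) A $K_W$-MMP over $X$ ends with a terminal $X_1$ such that $K_{X_1}$ is nef over $X$. We may assume that $r\colon W\to X_1$ is a morphism. The divisor $K_W+B_W-r^*K_{X_1}$ is anti-nef over $X$ and has effective pushforward to $X$. By the negativity lemma it is effective. So $r_*B_W\ge0$, and $X_1$ is of type $\epsilon$. Now run a $K_{X_1}$-MMP over $V$.

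(2) We may assume that $B_W$, $\pi^*Z$ and the exceptional locus together have snc support. Fix $A$ ample on $W$. For $\delta>0$ take a general effective $G\equiv-(K_W+B_W)+\delta A$ with small coefficients, and put $B=\pi_*(B_W+G)$. Then $K_X+B\equiv\delta\pi_*A$ and
$$\pi^*(K_X+B+cZ)=K_W+B_W+G+c\pi^*Z+\delta(\pi^*\pi_*A-A).$$
For small $c$ and all small $\delta$, the coefficients on the right are at most $1-\epsilon/2$. ∎

The following result replaces vanishing theorems.

**Proposition 3.7.** *There is a constant $C_d$, depending only on $d$, with the following property. Let $L$ be a nef and big $\mathbb Q$-Cartier Weil divisor on a normal variety $X$ of dimension $d$. Then $|K_X+mL|$ is birational for every integer $m\ge C_d\,w(L)^{d-1}/L^d$.*

*Proof.* Choose local coordinates at a very general point. Order monomials first by degree and then lexicographically. Taking the exponent of the least monomial defines a valuation $\nu$ on $K=k(X)$ with values in $\mathbb Z^d$.

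The Newton–Okounkov body of $L$ has volume $L^d/d!$ by [KK], and lies in $\{\alpha\ge0,\ |\alpha|\le w(L)\}$. Its minimal Euclidean width, and hence its inradius, is thus at least a dimensional constant times $L^d/w(L)^{d-1}$. For suitable $C_d$, its interior therefore contains a closed coordinate cube $Q$ of side $4/m$.

As $L$ is big, its value semigroup generates $\mathbb Z^{d+1}$. By [KK, Theorem 1.6], for $n\gg0$ every lattice point of $nQ$ is the value of a section of $nL$. Take $q=p^e\gg0$ and $n=\lfloor qm/3\rfloor$, so that $nQ$ has side at least $q$. We obtain $s_1,\dots,s_{q^d}\in H^0(X,nL)\subset K$ whose values are distinct modulo $q$. They form a basis of $K$ over $K^q$.

Let $K_0\subset K$ be generated by ratios of sections of $K_X+mL$, and fix $g\in K$. If $q$ is large, there is a rational $d$-form $\omega\ne0$ with
$$\omega,\ g\omega\in H^0(X,K_X+(qm-2n)L).$$
The trace $\operatorname{Tr}$ of the $e$-th Frobenius is non-zero on rational $d$-forms and satisfies $\operatorname{Tr}(a^q\omega)=a\operatorname{Tr}(\omega)$. It maps $H^0(K_X+qmL)$ to $H^0(K_X+mL)$. So the matrices
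$$A=(\operatorname{Tr}(s_is_j\omega)),\qquad A_g=(\operatorname{Tr}(s_is_jg\omega))$$
have entries in $H^0(K_X+mL)$. The matrix $A$ is invertible, because the pairing $(a,b)\mapsto\operatorname{Tr}(ab\omega)$ is non-degenerate.

Write $gs_j=\sum_l M_{lj}^q s_l$. Then $A_g=AM$, so $M$ has entries in $K_0$. The $q$-th power of the matrix $M$ represents multiplication by $g^q$ in the same sense, so it equals $g\cdot\mathrm{Id}$. Hence $g\in K_0$. ∎

We end with some facts about regular excellent surfaces, whose residue fields may be imperfect. A divisor $E$ over such a surface is reached by blowing up its successive centres $z_1,\dots,z_n$. This gives curves $E_1,\dots,E_n=E$. Sometimes an initial regular curve $E_0$ is also given. A centre is *free* if it lies on exactly one $E_i$, and *satellite* if it lies on two.

We use inversion of adjunction in the following form (see [Ko2, Theorem 2.29]). If $C$ is regular at $z$, $B\geq 0$ and $(B\cdot C)_z\le1$, then $C+B$ is lc at $z$. Likewise $B$ is lc at $z$ if $\operatorname{mult}_zB\le1$.

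**Lemma 3.8.** *Let $R$ be a connected reduced curve on a regular projective surface over any field. Let $m_1,m_2,\dots$ be the multiplicities of its strict transforms at successive infinitely near points $z_1\in R,z_2,\dots$. Then*
$$(K+R)\cdot R\ge\deg(z_1)\Big(\sum m_i(m_i-1)-2m_1\Big).$$

*Proof.* The $i$-th blowup lowers $(K+R)\cdot R$ by $\deg(z_i)m_i(m_i-1)$. For the final strict transform $R'$ this number is at least $-2h^0(\mathcal O_{R'})$. Each connected component of $R'$ meets the total transform of $E_1$, with intersection number divisible by its own $h^0$. So $h^0(\mathcal O_{R'})\le m_1\deg z_1$. ∎

**Lemma 3.9.** *Let $E_0$ be regular at $z$, and let $B\ge0$ satisfy $(B\cdot E_0)_z\le2$. Suppose that $bE_0+B$ is sub $\epsilon$-lc near $z$, where $b\in\mathbb R$. If $E$ is reached by blowing up $z$ and then only satellite points, then its log discrepancy for this pair satisfies*
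$$a(E)\ge\tfrac14\epsilon^2\operatorname{ord}_E(E_0).$$

*Proof.* Take regular parameters $x,y$ with $E_0=\{x=0\}$. For $s\in[0,1]$ let $v_s$ be the monomial valuation with weights $(1,s)$, and put $\varphi(s)=1-b+s-v_s(B)$. The function $v_s(B)$ is concave and non-decreasing, with initial slope $(B\cdot E_0)_z\le 2$. So $\varphi$ is $1$-Lipschitz.

The divisor with coprime weights $(u,v)$, where $0\le v\le u$, has log discrepancy $u\varphi(v/u)\ge\epsilon$. The divisor $E$ is of this form, so it suffices to show that $\varphi\ge\epsilon^2/4$.

Given $s$, Dirichlet's theorem provides such $(u,v)$ with $u\le2/\epsilon$ and $|us-v|\le\epsilon/2$. Then $\epsilon\le u\varphi(s)+\epsilon/2$, as required. ∎

## 4. Conic Bundles

The goal of this section is the following.

**Theorem 4.1.** *RCC Mori fibre spaces of type $\epsilon$ over surfaces are birationally bounded.*

Fix such a space $f_0\colon X\to S_0$, and put $\epsilon'=\epsilon/3$. The surface $S_0$ is $\mathbb Q$-factorial. By Theorem 3.2(1), all its birational models are RCC.

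Given $Z\ge0$ on $S_0$, choose $c$ for $f_0^*Z$ as in Lemma 3.6(2). Let $A$ be any ample divisor on $S_0$. Then $f_0^*A-\theta K_X$ is ample for small $\theta>0$. Multiplying a suitable divisor from Lemma 3.6(2) by $1-\theta$, we find $B_0\ge0$ such that
$$f_0^*A-(K_X+B_0)\text{ is ample},\qquad (X,B_0+cf_0^*Z)\text{ is }\tfrac\epsilon2\text{-lc}.\tag{4.1}$$
Apply Theorem 3.1(4) to three times this ample class. By convexity we get $B\ge B_0$ such that
$$K_X+B\equiv f_0^*A,\qquad (X,B+cf_0^*Z)\text{ is }\epsilon'\text{-lc}.\tag{4.2}$$

**Lemma 4.2.** *There is a birational morphism $\sigma\colon S_0\to S$ such that*

1. *$S$ is $\mathbb Q$-factorial and has no curve of negative self-intersection;*
2. *$S$ has $W\mathcal O$-rational singularities; and*
3. *there is an $\epsilon'$-lc pair $(X,B')$ with $K_X+B'\equiv0$ over $S$.*

*Proof.* Let $\mathcal N$ be a maximal set of curves on $S_0$ with negative definite intersection matrix. For an ample $\mathbb Q$-divisor $A$, choose $Z\ge0$ supported on $\mathcal N$ such that $L=A+Z$ is trivial on $\mathcal N$. Then $L$ is nef and big, and positive on all other curves.

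By (4.1) for $cA$ and Theorem 3.1(2), $L$ is semiample. It defines a morphism $\sigma$ contracting exactly $\mathcal N$. Since $\sigma_*A$ is $\mathbb Q$-Cartier for every ample $A$, the surface $S$ is $\mathbb Q$-factorial. Maximality of $\mathcal N$ gives the rest of (1). Part (2) follows from (4.1) and Theorem 3.2(2). Part (3) follows from (4.2), with $B'=B+cf_0^*Z$. ∎

Write $f=\sigma\circ f_0$. Since $p\neq2$, the generic fibre is a smooth conic, determined by a class $\alpha\in\operatorname{Br}(k(S))[2]$. Away from finitely many points of $S_0$, the map $f_0$ is a flat conic bundle of smooth varieties, with reduced discriminant $\Delta_0$. The class $\alpha$ is unramified along curves of $S_0$ not contained in $\Delta_0$. Put
$$\Delta=\sigma_*\Delta_0,\qquad D=4K_S+\Delta.$$

The preimage of a general very ample curve $H_0\subset S_0$ is a smooth conic bundle with $K^2=8-8g(H_0)-\Delta_0\cdot H_0$. Adjunction then gives the classical formula
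$$K_X^2\cdot f^*H=-D\cdot H\qquad\text{for all }H\in N^1(S).\tag{4.3}$$

**Lemma 4.3.** *Let $E$ be a divisor over $X$ whose valuation restricts to $m\operatorname{ord}_P$, where $m>0$ and $P$ is a divisor over $S$. Then $a(E,X,B')\ge m\epsilon'^2/4$.*

*Proof.* Work over the valuation ring of $P$. After an unramified extension, two coefficients of a diagonal equation of the conic have ratio minus a square, so the conic has a point. Such an extension changes neither log discrepancies nor multiplicities.

We may thus use the model $\mathbb P^1$, with closed fibre $E_0$. Its crepant boundary is $bE_0+B^h$, where $B^h\geq 0$ is horizontal and $B^h\cdot E_0=2$.

Put $m(E)=\operatorname{ord}_E(E_0)$. The minimum of $a(E)/m(E)$ is a log canonical threshold, so it is attained. Choose a minimiser $E=E_n$ with $n$ least. If $n=0$ we are done. Otherwise let $z=z_{j+1}\in E_j$ be the last free centre.

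If $(B^h\cdot E_j)_z\le1$, inversion of adjunction gives $a(E)/m(E)\ge a(E_j)/m(E_j)$. This contradicts the choice of $n$. As $m(E_j)(B^h\cdot E_j)_z\le2$, we conclude that $m(E_j)=1$. So $m(E)=\operatorname{ord}_E(E_j)$, and Lemma 3.9 applies. ∎

**Lemma 4.4.** *If $\ell$ is a mobile curve on $S$ with $\ell^2>0$, then $\ell^2\ge\epsilon'^2/24$.*

*Proof.* By Lemma 3.4, $\ell$ moves in a pencil with no fixed curve. This pencil has a base point, since $\ell^2>0$. Let $g\colon S'\to S$ be its normalised graph. For a general member write $g^*\ell=\ell'+Z$, where $\ell'$ is a fibre of $S'\to\mathbb P^1$ and $Z$ is exceptional. The divisor $\ell'$ is Cartier and $g$-ample.

Take a log resolution $W$ of $(X,B')$ with a morphism $h\colon W\to S'$, resolving also the preimage of $\operatorname{Exc}(g)$. Let $\Theta$ have coefficient $1$ on the divisors that are exceptional over $X$ or lie over $\operatorname{Exc}(g)$, and let it agree with $B'$ elsewhere. Over $S$ we have
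$$K_W+\Theta\equiv\Xi:=\sum_{E\subset\lfloor\Theta\rfloor}a(E,X,B')E.$$
No component of $\Xi$ dominates $S$.

Run a $(K_W+\Theta)$-MMP over $S'$, keeping the same notation. It contracts no divisors except components of $\Xi$. At the end $\Xi$ is nef over $S'$, so $\Xi+6h^*\ell'$ is nef over $S$.

By Zariski's lemma, $\Xi=t_Ph^*P$ over the generic point of each curve $P\subset S'$. If $P$ is not $g$-exceptional then $t_P=0$, since a divisor of $X$ dominating $P$ survives with coefficient $0$. If $P$ is exceptional then $t_P\ge\epsilon'^2/4$, by Lemma 4.3.

Restrict $\Xi+6h^*\ell'$ to a general very ample surface in $W$ and push it forward to $S'$. The result is a positive multiple of $\sum t_PP+6\ell'$, and it is $g$-nef by the projection formula. So $\sum t_PP-6Z$ is $g$-nef and exceptional, which gives $6Z\ge\sum t_PP$. Therefore $\ell^2=Z\cdot\ell'\ge\epsilon'^2/24$. ∎

The next result replaces the canonical bundle formula. It allows boundary components that are inseparable or wildly ramified over $S$.

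**Proposition 4.5.** *Let $H,M$ be nef on $S$, with $D\cdot H>0$ and $M\cdot H>0$. Then there is a mobile rational curve $\ell\subset S$ with*
$$M\cdot\ell\le\kappa\,\frac{M\cdot H}{D\cdot H},$$
*where $\kappa=25/\epsilon'$. If $K_S\cdot H\ge0$, we may take $\kappa=5$.*

*Proof.* Put $e=D\cdot H$. Take $B$ as in (4.2), with $A$ so small that $a:=A\cdot\sigma^*H\le\epsilon'e/100$. Let $\Gamma_j$ be the horizontal components of $B$, with coefficients $b_j$ and degrees $d_j$ over $S$. Then $\sum b_jd_j=2$.

Since $\rho(X/S_0)=1$, we can write $\Gamma_j\equiv\frac{d_j}2(-K_X-f_0^*\gamma_j)$, and the vertical part of $B$ is a pullback. Hence $A+\sum\frac{b_jd_j}2\gamma_j$ is numerically effective. So some component $\Gamma$, with data $b,d,\gamma$, has $\gamma\cdot\sigma^*H\ge-a$. By (4.3),
$$\Gamma^2\cdot f^*H=-\tfrac{d^2}4(e+4\gamma\cdot\sigma^*H)\le-\tfrac{d^2}4(e-4a).$$
Let $\Gamma^\nu$ be the normalisation of $\Gamma$. Adjunction and $1-b\ge\epsilon'$ give
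$$\begin{aligned}K_{\Gamma^\nu}\cdot f^*H&\le(K_X+B+(1-b)\Gamma)\cdot\Gamma\cdot f^*H\\&\le da-(1-b)\tfrac{d^2}4(e-4a)\ \le\ -\tfrac15(1-b)d^2e.\end{aligned}$$
Apply Theorem 3.3 on $\Gamma^\nu$ and take the image of the resulting curve in $S$. This proves the inequality with constant $25/((1-b)d)\le25/\epsilon'$.

If $\Gamma^\nu\to S$ is separable, the ramification formula gives $K_{\Gamma^\nu}\cdot f^*H\ge dK_S\cdot H$. So when $K_S\cdot H\ge0$ the map is inseparable. Then $d\ge p\ge7$, and $(1-b)d\ge d-2\ge5$. ∎

**Lemma 4.6.** *Fix $C>0$. Consider conics over $k(V)$, where $V$ is a normal $\mathbb Q$-factorial surface with a reduced divisor $\Delta_V$ and a nef Weil divisor $L$ such that*

- *the conic is unramified along every curve of $V$ not in $\Delta_V$;*
- *$1\le L^2\le C$, and $L\cdot\ell\ge1/C$ for every mobile curve $\ell$; and*
- *$CL-K_V$ and $CL-K_V-\Delta_V$ are nef.*

*The corresponding threefolds are birationally bounded.*

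*Proof.* Let $\ell$ be a curve with multiplicity $\mu\ge1$ at a very general point. Lemma 3.8 on the minimal resolution and the Hodge index theorem give
$$\mu(\mu-3)\le\ell^2+K_V\cdot\ell\le(L\cdot\ell)^2+C\,L\cdot\ell.$$
So $\mu/(L\cdot\ell)$ is bounded, and hence so is $w(L)$. By Proposition 3.7, $|K_V+mL|$ is birational for a bounded $m$.

Take a log resolution $V'$ of $(V,\Delta_V)$ on which the moving part $M$ of this system is free. Let $\bar V$ be the image of $|M|$. Its degree is $M^2\le(C+m)^2C$.

Let $\Sigma$ be the sum of the strict transform of $\Delta_V$ and all exceptional curves. After a $(K_{V'}+\Sigma)$-MMP over $\bar V$, the divisor $K+\Sigma+4M$ is nef by the cone theorem [Ta]. Since $(K_{V'}+M)\cdot M\ge-2$, we obtain
$$\Sigma\cdot M\le(K_{V'}+\Sigma+4M)\cdot M\le\operatorname{Vol}(K_{V'}+\Sigma+5M)\le(6C+5m)^2C.$$
So $\bar V$ and the one-dimensional part $\bar\Sigma$ of the image of $\Sigma$ have bounded degree. The surfaces $U=\bar V_{\rm sm}\setminus\bar\Sigma$ are therefore fibres of one smooth family $\mathcal U\to\mathcal T$ of finite type over $\mathbb Z[\frac12]$. By purity, the class of the conic comes from $H^2(U,\mu_2)$.

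We conclude by Noetherian induction on $\mathcal T$. Over a geometric generic point, $H^2(U,\mu_2)$ is finite. By de Jong's period-index theorem [dJ], each of its elements becomes a symbol $(a,b)$ on a dense open set. Spread out these classes and identities. By constructibility and generic base change [De, Théorème 1.9], they account for all classes on all geometric fibres over a non-empty open subset of $\mathcal T$. There the conics belong to the finitely many families $x^2=ay^2+bz^2$. ∎

*Proof of Theorem 4.1.* Every curve on $S$ is nef. So the nef cone, the pseudo-effective cone and the closed positive cone of $S$ coincide. We consider three cases.

*Case 1: $K_S\equiv0$ and $\Delta=0$.* On a log resolution of $S$, the class $\alpha$ ramifies at most along trees of smooth rational curves. Suppose the ramification locus is non-empty, and let $P$ be a leaf of it. By the reciprocity law [AM], the residue of $\alpha$ in $k(P)^*/k(P)^{*2}$ has odd order at no more than one point. It is therefore trivial, a contradiction. So $\alpha$ is unramified.

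On the minimal resolution $V$ of $S$, the class $-K_V$ is numerically effective. As $V$ is RCC, it is rational, Enriques or K3. If $V$ is rational then $\alpha=0$, and $X$ is rational. An Enriques surface carries a nef divisor of square $2$. An RCC K3 surface has Picard number $22$ by the decomposition of the diagonal [BS], so it carries such a divisor by Shimada's theorem [Sh]. In these two cases Lemma 4.6 applies with $\Delta_V=0$.

*Case 2: $K_S$ is nef and $\rho(S)\ge2$.* We show that $D\equiv0$, which returns us to Case 1. If not, there is a nef $H$ with $H^2=0$ and $D\cdot H>0$. Fix an ample $A$ with $A\cdot H\le D\cdot H/5$. For $N>0$, Proposition 4.5 with $M=NH+D+A$ gives a mobile rational curve $\ell$ with
$$NH\cdot\ell+D\cdot\ell+A\cdot\ell\le6.$$
These curves have bounded $A$-degree, so they lie in finitely many classes. For large $N$ we must have $H\cdot\ell=0$, and hence $\ell^2=0$.

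By Lemma 3.4, uncountably many conjugates of $\ell$ are fibres of one fibration of $S$. So the general fibre is a rational curve in the smooth locus, and $K_S\cdot\ell$ is an even integer. Since $0\le4K_S\cdot\ell\le D\cdot\ell\le6$, this integer is zero. The fibration is thus quasi-elliptic, which is impossible for $p>3$.

*Case 3: neither of the above holds.* By the surface MMP [Ta], either $\rho(S)=1$, or $\rho(S)=2$ and $S$ has a ruling with general fibre $F$.

If $\rho(S)=1$, let $M$ be the ample class with $M^2=1$. If $\rho(S)=2$, put $M=F+F'$, where $F'$ is nef, $F'^2=0$ and $F\cdot F'=1$. In both cases every mobile curve satisfies $M\cdot\ell\ge\epsilon'/5$. This is Lemma 4.4 in the first case. In the second, either $F\cdot\ell\ge1$ or $\ell\equiv F$.

Proposition 4.5 and Theorem 3.3 now bound $D\cdot H/M\cdot H$ and $-K_S\cdot H/M\cdot H$ from above, for all nef $H\not\equiv0$. Since $\Delta$ is nef, it follows that $C_1M\pm K_S$ and $C_1M-\Delta$ are nef for a bounded $C_1$.

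There is a Weil divisor $L$ such that $L-M$ and $C_2M-L$ are nef, with $C_2$ bounded. If $\rho(S)=1$, take a suitable multiple of an ample divisor among $\pm K_S,\Delta$. If $\rho(S)=2$, choose an integer $n$ such that $L=-K_S+nF\equiv2F'+tF$ with $1\le t<2$. Lemma 4.6 completes the proof. ∎

## 5. Del Pezzo Fibrations

We first bound log canonical thresholds on the generic fibre itself, since the boundary need not be lc on closed fibres.

**Lemma 5.1.** *There is $\lambda=\lambda(\epsilon)>0$ with the following property. Let $T$ be a regular projective surface over any field, with $-K_T$ ample and $K_T^2\le9$. Suppose $(T,B)$ is $\epsilon$-lc and $B\equiv-\beta K_T$ with $\beta\le2$. Then $(T,B+\lambda D)$ is lc for every effective $D\equiv-K_T$.*

*Proof.* Let $C$ be a prime curve with a point of multiplicity $m$. By Lemma 3.8 and the Hodge index theorem, $m(m-3)\le(K_T\cdot C)^2$. Hence $m\le-4K_T\cdot C$, and at every closed point
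$$\operatorname{mult}_zD\le36.\tag{5.1}$$
So $(T,D/36)$ is lc. Let $c>1$ be the log canonical threshold of $B$. By convexity it suffices to bound $1-1/c$ away from zero.

We may assume $1/c>1-\epsilon/2$. Then $c$ is computed by an exceptional divisor $E=E_n$, which we choose with $n$ least. We have
$$1-1/c=a(E,T,B)/a(E,T,0).$$
If $n=1$, this is at least $\epsilon/2$. Otherwise let $z=z_{j+1}$ be the last free centre, and let $\mu_i$ be the multiplicity of the strict transform of $B$ at $z_i$. As $E_j$ does not compute $c$, inversion of adjunction gives the first inequality in
$$1/c<(B\cdot E_j)_z\le\mu_j\le\dots\le\mu_1\le2/c.$$
A satellite point among $z_2,\dots,z_j$ would give $\mu_1\ge2\mu_j$, by the proximity inequality. So these points are free, and $a(E_j,T,0)=j+1$. It follows that $a(E,T,0)\le(j+2)\operatorname{ord}_E(E_j)$. By Lemma 3.9,
$$1-1/c\ge\frac{\epsilon^2}{4(j+2)}.$$

It remains to bound $j$. Let $B_1$ be the part of $B$ passing through $z_1$. By the Hodge index theorem, $B_1^2\le36$. Apply Lemma 3.8 to each component of $B_1$, and Noether's intersection inequality to each pair of distinct components. As the coefficients are at most $1-\epsilon$ and $K_T$ is negative, this yields
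$$\sum_{i\le j}\mu_i^2\le36+2\mu_1+(1-\epsilon)\sum_{i\le j}\mu_i.$$
Each term $\mu_i(\mu_i-1+\epsilon)$ is at least $\epsilon/4$, and $\mu_1\le 2$. So $j\le160/\epsilon$. ∎

**Theorem 5.2.** *Mori fibre spaces $X\to\mathbb P^1$ of type $\epsilon$ are birationally bounded.*

*Proof.* The generic fibre $T$ is a regular del Pezzo surface. Since $p>5$, it is geometrically canonical [BT, Theorem 3.7]. So a general fibre $F$ is a canonical del Pezzo surface, and $1\le K_T^2\le9$.

Let $b_0$ be least such that $-K_X+b_0F$ is pseudo-effective. Let $b_1$ be least such that $-K_X+b_1F$ is nef. Put $\lambda=\lambda(\epsilon/2)$. For $b>b_0$ take an effective $D\equiv-K_X+bF$, and take $B$ from Lemma 3.6(2) with $K_X+B$ small.

By Lemma 5.1, the non-lc locus of $(X,B+\lambda D)$ is vertical. By Lemma 3.5, $K_X+B+\lambda D+6F$ is then non-negative on the horizontal extremal ray. Letting $K_X+B\to0$ and $b\to b_0$ gives $b_1\le b_0+6/\lambda$.

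Put $L=-K_X+(\lceil b_1\rceil+1)F$ and $N=6/\lambda+2$. Then $L$ is ample, $L-F$ is nef, and $L-aF$ is not pseudo-effective for $a>N$. By Siu's bigness criterion,
$$1\le L^2\cdot F\le L^3\le3N\,L^2\cdot F\le27N.$$

Let $F$ be the fibre through a very general point $x$. An effective divisor in the class of $L$ has the form $aF+D'$, with $a\le N$ and $F\not\subset\operatorname{Supp}D'$. The proof of (5.1), applied on the minimal resolution of $F$, gives $\operatorname{mult}_x(D'|_F)\le36$. So $w(L)\le N+36$.

By Proposition 3.7, $|K_X+mL|$ is birational for a bounded $m$. Its volume is at most $m^3L^3$, because $-K_X$ is pseudo-effective. ∎

## 6. Prime Fano Threefolds

In this section $X$ is a $\mathbb Q$-factorial terminal Fano threefold with $\rho(X)=1$. It is RCC by [GNT].

### 6.1. Pencils

A *pencil* on $X$ is a resolution $\pi\colon Y\to X$ together with a contraction $Y\to\mathbb P^1$. We write $T$ for its generic fibre and $F$ for a general closed fibre.

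**Proposition 6.1.** *If $K_T$ is not pseudo-effective for some pencil, then $X$ is birational to a Mori fibre space of type $\frac12$ with positive dimensional base.*

*Proof.* Every ample class $D$ on $Y$ is represented by an snc boundary with coefficients at most $\frac12$, so we can run a $(K_Y+D)$-MMP. Let $\Psi$ be the set of ample classes $D$ for which $K_Y+D$ is pseudo-effective but not big. It meets each ray of the ample cone once, and it is connected.

For $D\in\Psi$, choose an MMP $Y\dashrightarrow Y_D$. The boundary is big, so Theorem 3.1(2) shows that $K+D\equiv g^*A$ on $Y_D$. Here $g\colon Y_D\to V_D$ is a contraction and $A$ is ample. The number $\dim V_D\le2$ does not depend on the choices made. For all $D_1$ in some neighbourhood $U_D$ of $D$, the steps of $Y\dashrightarrow Y_D$ are also $(K+D_1)$-negative.

Let $\Psi_+=\{D\in\Psi:\dim V_D>0\}$.

*The set $\Psi_+$ is open in $\Psi$.* Let $D\in\Psi_+$, and let $A_0$ be ample and Cartier on $V_D$. Fix $\theta>0$ such that $(1-\theta)A-6\theta A_0$ is ample. Any $D'\in\Psi$ near $D$ equals $(1-\theta)D+\theta D_1$ for some $D_1\in U_D$.

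Run a $(K+D_1)$-MMP on $Y_D$ over $V_D$. It is also a $(K+D')$-MMP, so it ends with a minimal model over $V_D$. There
$$K+D'\equiv\theta(K+D_1+6g^*A_0)+g^*((1-\theta)A-6\theta A_0)$$
is nef and non-zero. So $D'\in\Psi_+$.

*The set $\Psi_+$ is non-empty.* Choose an ample $D$ such that $(K_Y+D)|_T$ is pseudo-effective but not big. After a $(K_Y+D)$-MMP over $\mathbb P^1$, the divisor $K+D+7F$ is nef, non-zero and not big. So $D+7F\in\Psi_+$.

*The set $\Psi_+$ is not all of $\Psi$.* Choose a small exceptional $E\ge0$ such that $D=-\pi^*K_X-E$ is ample. As $X$ is terminal, $K_Y+D$ is effective and exceptional. So $D\in\Psi\setminus\Psi_+$.

By connectedness there are $D\in\Psi\setminus\Psi_+$ and $D'\in\Psi_+\cap U_D$. The variety $Y_D$ carries a numerically trivial $\frac12$-lc pair, so it is of type $\frac12$. We may choose $Y_{D'}$ to be a birational contraction of $Y_D$, so it is also of type $\frac12$. Finally $-K_{Y_{D'}}$ is big over $V_{D'}$, and Lemma 3.6(1) applies. ∎

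**Proposition 6.2.** *If $K_T$ is pseudo-effective, then $G=\pi_*F$ satisfies $G^3\ge14^{-3}$.*

*Proof.* Put $\eta=G^3$ and $N=(\pi^*G-F)|_T$. Then $N$ is effective and nef, and $N^2=\eta$. The surface $T$ maps birationally onto the generic member of the pencil. By adjunction,
$$K_T\cdot N\le(K_X+G)\cdot G^2\le\eta.$$
A component of $N$ of positive $N$-degree lies over a curve of $X$, along which $G$ is generically Cartier. Its coefficient is therefore an integer. So $N\cdot\operatorname{Supp}N\le\eta$.

We may extend the ground field of $T$ to its separable closure. Let $h\colon T\to T_0$ be the minimal model [Ta]. It is regular, and its canonical divisor $K_0$ is nef. Write $K_T=h^*K_0+\sum e_i$, where the $e_i$ are the total transforms of the exceptional curves. Then $N\cdot h^*K_0\le\eta$ and $\sum N\cdot e_i\le\eta$.

The reduced curve $R=\operatorname{Supp}h_*N$ is the support of a nef and big divisor, so it is connected. Let $m$ be its largest multiplicity at a point. Since $h^*R\le\operatorname{Supp}N+m\sum e_i$, we have
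$$N\cdot h^*R\le(m+1)\eta.$$
We now apply the Hodge inequality $\eta\,Q^2\le(N\cdot h^*Q)^2$ to a suitable divisor $Q$ on $T_0$.

If $m\ge4$, take $Q=K_0+R$. By Lemma 3.8, $Q^2\ge m(m-3)$. Hence $\eta\ge m(m-3)/(m+2)^2\ge1/9$.

Suppose that $m\le3$. For a prime curve $\Gamma$ put $d_\Gamma=h^0(\mathcal O_\Gamma)$. This is a power of $p$, and it divides the degree of every line bundle on $\Gamma$. Moreover $(K_0+\Gamma)\cdot\Gamma$ is either non-negative or equal to $-2d_\Gamma$.

We choose a nef Weil divisor $\Phi\not\equiv0$ with either $\Phi=K_0$ or $0\le\Phi\le6R$. If $K_0\not\equiv0$, take $\Phi=K_0$. If $K_0\equiv0$ and some component of $R$ has non-negative square, take that component. Otherwise $\Gamma^2=-2d_\Gamma$ for every component, and there are two possibilities.

- Two components with $d_{\Gamma_1}<d_{\Gamma_2}$ meet. Then $d_{\Gamma_2}\ge7d_{\Gamma_1}$, and $\Phi=2\Gamma_1+\Gamma_2$ is nef.
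- All the $d_\Gamma$ are equal. Divide the intersection matrix by their common value. As it is not negative definite, its graph contains an extended Dynkin diagram as a subgraph. The null root of that diagram is nef and has coefficients at most $6$.

Since $R$ supports a big divisor, some component $\Gamma$ has $\Phi\cdot\Gamma\ge d_\Gamma$. Put $Q=\Gamma+2\Phi$. Then
$$Q^2\ge-2d_\Gamma-K_0\cdot\Gamma+4\Phi\cdot\Gamma\ge1,\qquad N\cdot h^*Q\le52\eta.$$
So $\eta\ge52^{-2}>14^{-3}$. ∎

### 6.2. Multiplicities

The next lemma shows that a high multiplicity at a point spreads along a curve.

**Lemma 6.3.** *Let $Y$ be a $\mathbb Q$-factorial terminal threefold, and let $Y\to V$ be a $K_Y$-negative extremal contraction, possibly to a point. Let $y$ be a smooth point lying on a contracted curve. Let $\tau\colon Y'\to Y$ be its blowup, with exceptional divisor $P$.*

*Suppose that $D\ge0$, that $\operatorname{mult}_yD\ge10$, and that $\tau^*D-P$ is not ample over $V$. Then some contracted curve $C$ through $y$ has $\operatorname{mult}_CD>1$. If the coefficients of $D$ are at most $1$, we may choose $C$ so that its strict transform spans an extremal ray of $\overline{NE}(Y'/V)$.*

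*Proof.* The cone $\overline{NE}(Y'/V)$ has two extremal rays. One is spanned by a line in $P$, on which $P$ is negative and $\tau^*D-P$ is positive. So the other ray $R$ has $P\cdot R>0$ and $(\tau^*D-P)\cdot R\le0$.

Let $D'$ be the strict transform of $D$. Then
$$K_{Y'}+D'=\tau^*K_Y+(\tau^*D-P)+(3-\operatorname{mult}_yD)P,$$
so $(K_{Y'}+D')\cdot R\le-7P\cdot R$. As $P$ is Cartier, the first alternative of Lemma 3.5 is impossible. Thus $R$ is a limit of rays spanned by contracted curves in the non-lc locus of $(Y',D')$.

One of these curves has positive intersection with $P$. Its image $C$ passes through $y$, and $(Y,D)$ is not lc along $C$. So $\operatorname{mult}_CD>1$. If the coefficients of $D$ are at most $1$, the non-lc locus contains only finitely many curves, and one of them spans $R$. ∎

**Theorem 6.4.** *Suppose that $K_T$ is pseudo-effective for every pencil on $X$. Let $H$ be the ample class with $H^3=1$. Then $w(H)\le10^4$.*

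*Proof.* Write $\deg D=H^2\cdot D$. By Lemma 3.4, a mobile prime divisor is linearly equivalent to a positive multiple of $\pi_*F$ for some pencil. By Proposition 6.2, its degree is at least $1/14$.

Suppose that $w(H)>10^4$. Then through each very general point $x$ there is a prime divisor $G_x$, of degree $\delta$ and multiplicity $\mu$ at $x$, with
$$\mu\ge10^4\delta>700.$$
We take the $G_x$ to be conjugate, so that $\mu$ and $\delta$ do not depend on $x$.

*Step 1: curves of high multiplicity.* Call a curve through $x$ a *Seshadri curve* at $x$ if its strict transform spans an extremal ray on the blowup of $x$. Since $H^3=1$, such a curve satisfies $H\cdot C\le\operatorname{mult}_xC$.

Let $\mathcal D_x$ be the set of effective $\mathbb Q$-divisors $D$ with $\deg D\le1/14$ and $\operatorname{mult}_xD\ge10$. The components of such a $D$ through $x$ have coefficient at most $1$. Discard the other components and apply Lemma 6.3, noting that $D^3<1$. We find that

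$(*)$ every $D\in\mathcal D_x$ has multiplicity greater than $1$ along some Seshadri curve at $x$.

Let $\mathcal C_x$ be the set of Seshadri curves $C$ at $x$ such that $\operatorname{mult}_CD\ge1$ for *all* $D\in\mathcal D_x$. We claim that $\mathcal C_x$ is non-empty.

Put $D_0=\frac{10}\mu G_x\in\mathcal D_x$. The Seshadri curves with $\operatorname{mult}_CD_0>\frac12$ lie in $\operatorname{Sing}G_x$, so there are finitely many, say $C_1,\dots,C_r$. If $\mathcal C_x$ is empty, choose $D_j\in\mathcal D_x$ with $\operatorname{mult}_{C_j}D_j<1$. After adding divisors that avoid $x$, we may assume that $nD_0,\dots,nD_r$ are linearly equivalent Weil divisors, for some $n$.

Take $N$ members in general position in the system they span, and let $D\in\mathcal D_x$ be their sum divided by $nN$. Along any curve $C$ through $x$, at most $r$ of these members exceed the minimal multiplicity of the system. Hence
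$$\operatorname{mult}_CD\le\min_j\operatorname{mult}_CD_j+r\,w(H)/N.$$
For large $N$ this contradicts $(*)$, which proves the claim.

*Step 2: these curves form a fibration.* Take $C\in\mathcal C_x$, so that $\operatorname{mult}_CG_x\ge\mu/10$. For very general $y\in C$ we have $\frac{100}\mu G_x\in\mathcal D_y$. So every member of $\mathcal C_y$ lies in $\operatorname{Sing}G_x$. For all but finitely many such $y$, this forces $\mathcal C_y=\{C\}$.

By conjugation, every $\mathcal C_x$ consists of a single curve $C_x$. Moreover $C_y=C_x$ for all but countably many $y\in C_x$. Taking $y$ to be a smooth point of $C_x$ gives $H\cdot C_x\le1$.

The Hilbert point of $C_x$ is fixed by $\operatorname{Aut}(k/k_0(x))$, so it is defined over the perfect closure of $k_0(x)$. After composition with a power of Frobenius, the assignment $x\mapsto[C_x]$ is therefore a rational map defined over $k_0$. It contracts $C_x$, and every very general point of the fibre through $x$ lies on $C_x$.

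Resolve this map and take the Stein factorisation. We obtain a resolution $Y_0\to X$ and a contraction $f\colon Y_0\to Z$ onto a surface. Over a dense open subset of $Z$ the fibres are irreducible curves. The reduced fibres over very general points are the strict transforms of the curves $C_x$.

*Step 3: a horizontal exceptional divisor.* Run a $K_{Y_0}$-MMP over $X$, defined over $k_0$. It ends with $X$, because $X$ is terminal and $\mathbb Q$-factorial.

This MMP cannot be an isomorphism on $f^{-1}(Z^0)$ for a dense open $Z^0\subset Z$. Otherwise the closure of the preimage of a curve in $Z^0$ would be disjoint from a fibre, contradicting $\rho(X)=1$.

A step whose exceptional locus does not dominate $Z$ can be avoided by shrinking $Z^0$. So we reach a terminal model $\pi\colon Y\to X$ containing some $f^{-1}(Z^0)$ as a smooth open subset, such that the next step $g\colon Y\to V$ contracts a divisor $E$ dominating $Z$.

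There is a $g$-contracted curve $\Gamma$ through a very general point of $E$ with $-E\cdot\Gamma\le5$. Indeed $-(K_Y+E)\equiv-(1+a)E$ over $V$, with $a>0$. If $g(E)$ is a point, use adjunction and Theorem 3.3 on the normalisation $E^\nu$. If $g(E)$ is a curve, use adjunction on a general fibre of the Stein factorisation of $E^\nu\to g(E)$.

For very general $z\in Z$, let $C_z$ be the reduced fibre. Choose a very general point $x$ on it, and let $G_z\subset Y$ be the strict transform of $G_x$. Write $\pi^*G_x=G_z+\sum r_jE_j$, with $E_j$ exceptional and $r_j\ge0$.

Every very general reduced fibre $C$ satisfies $\pi^*G_x\cdot C\le\delta$, $E_j\cdot C\ge0$ and $E\cdot C\ge1$. Choosing $C\not\subset G_z$ shows that the coefficient of $E$ is at most $\delta$. Also $\pi$ contracts $\Gamma$, and $\Gamma$ lies in no $E_j$ other than $E$. Therefore
$$\operatorname{mult}_{C_z}G_z\ge\mu/10,\qquad G_z\cdot C\le\delta,\qquad G_z\cdot\Gamma\le5\delta.\tag{6.1}$$

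*Step 4: the contradiction.* Let $e\in\Gamma$ be very general in $E$, and put $z=f(e)$. No curve in $E$ through $e$ is contracted by $f$. Since $\operatorname{mult}_eG_z\ge\mu/10>5\delta$, (6.1) gives $\Gamma\subset G_z$.

The divisor $D=\frac{100}\mu G_z$ satisfies $\operatorname{mult}_eD\ge10$ and $D\cdot\Gamma\le1$. Lemma 6.3, applied to $g$, gives a curve $\Gamma_e\subset E$ through $e$ with
$$\operatorname{mult}_{\Gamma_e}G_z>\mu/100>\delta.$$
By (6.1), $G_z$ contains every very general fibre meeting $\Gamma_e$. As $G_z$ is prime, it is the closure of the union of these fibres. So its image in $Z$ is a curve.

Since $G_z$ contains $\Gamma$, this curve is the closure of $f(\Gamma)$. The fibres are irreducible, so only one prime divisor dominates it. Hence $G_z$ does not depend on $e$. By (6.1), this one prime divisor is singular along the infinitely many curves $C_{f(e)}$, which is impossible. ∎

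## 7. Birational Boundedness

We can now prove the results stated in the introduction.

*Proof of Theorem 1.2.* If $K_T$ is not pseudo-effective for some pencil, then Proposition 6.1 gives (1). Its proof works over any algebraically closed field of characteristic $p>5$. Such a pencil over a larger field can be spread out and specialised, so in the remaining case we may assume that $k$ is uncountable.

Put $L=-K_X$ and $v=L^3$. Theorem 6.4 gives $w(L)\le10^4v^{1/3}$. By Proposition 3.7, $|K_X+nL|$ is birational for every integer $n\ge10^8C_3v^{-1/3}$.

Take the least such $n$. Since $K_X+L=0$, we have $n\ge2$. Then $m=n-1$ is positive, $|-mK_X|$ is birational, and $m^3v\le(10^8C_3)^3$. This gives (2). ∎

*Proof of Theorem 1.1.* The hypotheses are stable under extension of algebraically closed fields. A birational map to a hypersurface can be spread out and specialised. So we may assume that $k$ is uncountable.

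A log resolution $W$ of $(X,B)$ shows that $X$ is of type $\epsilon$. Let $X_1\to X$ be the terminal model in the proof of Lemma 3.6(1). The pullback of $K_X+B$ to $X_1$ is $K_{X_1}+B_1$, with $B_1\ge0$, and it is anti-nef.

Suppose that $K_W$ is pseudo-effective. Then so is $K_{X_1}$, which forces $B_1=0$ and $K_{X_1}\equiv0$. Thus $B=0$, $K_X\equiv0$ and $X$ is canonical, contrary to assumption.

By Lemma 3.6(1), $X$ is therefore birational to a Mori fibre space $X'\to Z$ of type $\epsilon$. By Theorem 3.2(1), $X'$ and all its birational models are RCC.

If $Z$ is a surface, apply Theorem 4.1. If $Z$ is a curve then $Z\cong\mathbb P^1$, and we apply Theorem 5.2. If $Z$ is a point, apply Theorem 1.2. In its first case we conclude by Theorem 4.1 or Theorem 5.2 with $\epsilon=\frac12$. In its second case $X'$ carries a birational system of bounded volume. All the resulting bounds depend only on $\epsilon$. ∎
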